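\documentclass[10pt]{amsart}
\usepackage{a4,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\operatorname{err}}

\begin{document}
\title[Rigidity of Sobolev spaces]{Rigidity of Sobolev spaces and reduced $C^*$-algebras on duals of Kazhdan groups with expanding links}
\author{Claude}
\date{Autonomous unpublished manuscript}

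\begin{abstract}
For icc groups with the rapid decay property and a strong form of \.Zuk's spectral condition, we prove that every stable isomorphism of group von Neumann algebras is unitarily conjugate to one which identifies the reduced $C^*$-algebras and all Sobolev spaces. Within this class the von Neumann algebra therefore determines the sharp Sobolev exponents and the $K$-theory. The class contains Gromov's random groups at densities between $1/3$ and $1/2$ and the $\widetilde A_2$-groups of large order. For the torsion-free groups in these two families, the von Neumann algebra determines the integral homology and the $\ell^2$-Betti numbers.
\end{abstract}

\maketitle

\section{Introduction}

Sobolev inequalities see dimension, whereas measure theory does not. On the torus, the inequality
\begin{equation}\label{eq-sob}
\Big(\sum_{g\in\Gamma}\frac{|\widehat f(g)|^2}{(1+|g|)^{d(\frac2p-1)}}\Big)^{\frac12}\lesssim\norm{f}_{L^p(\widehat\Gamma)},\qquad 1<p<2,
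\end{equation}
with $\Gamma=\Z^m$ holds exactly when $d\geq m$, although the algebras $L^\infty(\mathbb T^m)$ are all isomorphic.

Youn \cite{Yo18} studied (\ref{eq-sob}) on compact matrix quantum groups of Kac type. The optimal $d$ is the growth order for duals of groups of polynomial growth, and it is $3$ for $\widehat{\mathbb F_N}$ and for the free orthogonal and free permutation quantum groups. The endpoint case is Nica's degree of rapid decay \cite{Ni10,Ni17}. These results attach a dimension to a non-commutative space, and it is natural to ask whether the von Neumann algebra $L^\infty(\widehat\Gamma)=L\Gamma$ knows it. In general it does not: $L(\Z^m*\Z)\cong L\mathbb F_2$ for every $m\geq1$.

For icc groups with property (T), this question belongs to the rigidity problem that originates in \cite{Co80}. Connes conjectured that $L\Gamma$ determines such a group. The conjecture was disproved in \cite{Op26a,Zh26}. Positive results are known for special families: lattices in $Sp(n,1)$ \cite{CH89}, wreath-like products \cite{CIOS23} and, by the recent preprint \cite{Op26b}, Kazhdan lattices over local fields of characteristic zero. A related question is whether $L\Gamma$ determines the $\ell^2$-Betti numbers of $\Gamma$ \cite{CS05}. Without property (T), the isomorphism $L\mathbb F_2\cong L\mathbb F_3$ of \cite{Op26c} answers it negatively. None of these results applies to random Kazhdan groups or to lattices in positive characteristic.

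The main purpose of this paper is to show that a sufficiently strong form of property (T) forces the measure theory of $\widehat\Gamma$ to determine its topology and its smooth structure. We use a quantitative version $(Z_A)$ of the spectral criterion of \cite{BS97,Zu03}; see Definition \ref{def-Z}. Write $H^s(\Gamma)$ for the Sobolev spaces of the word length. Let $\Gamma,\Lambda$ be icc groups for which $H^\sigma\subseteq L^\infty$, and assume that both have $(Z_A)$ for a constant $A$ depending only on $\sigma$. We prove (Theorem \ref{thm-main}) that every isomorphism $L\Gamma\cong(L\Lambda)^t$ is unitarily conjugate to an isomorphism $\theta:L\Gamma\to PM_r(L\Lambda)P$, where $P\in M_r(C^*_r\Lambda)$, such that
\begin{equation}\label{eq-main}
\theta(C^*_r\Gamma)=PM_r(C^*_r\Lambda)P,\qquad \theta(H^s(\Gamma))=PM_r(H^s(\Lambda))P\quad(s\geq0).
\end{equation}
This has the following consequences.
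\begin{enumerate}
\item (Corollary \ref{cor-sob}) $\Gamma$ and $\Lambda$ satisfy the same inequalities (\ref{eq-sob}), and $C_r^*\Gamma$ and $C_r^*\Lambda$ are stably isomorphic.
\item (Corollary \ref{cor-K}, Example \ref{ex-final}) Among random groups at densities in $(\frac13,\frac12)$, the factor determines the integral homology, the $\ell^2$-Betti numbers, and the number of relators minus the number of generators.
\item (Example \ref{ex-final}) Among torsion-free $\widetilde A_2$-groups of large order, the factor determines the order of the building. No linearity is assumed.
\end{enumerate}
The condition $(Z_A)$ is stronger than property (T), and we need it for both groups. We do not prove that $\Gamma\cong\Lambda$.

The proof starts from approximations of the generators of $\Gamma$ by polynomials in $\Lambda$, with no control on the degree. In Section \ref{sec-red} we show that, after a change of gauge, the error can be divided by $L^N$ while the degree is multiplied only by $L$. In Section \ref{sec-reg} we iterate this in both directions and obtain Sobolev regularity. Rapid decay enters in Section \ref{sec-exp}, where this regularity is improved to exponential decay.

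Several ingredients come from elsewhere. The use of links is Garland's method \cite{Ga73}, which was applied to approximate representations in \cite{DGLT20}. Correcting an approximate homomorphism by averaging goes back to \cite{BLR93}, and doing so on a larger space to \cite{GH17}. We also use the Newton--Schulz iteration for the polar decomposition and the exponential weights of \cite{CT73}.

\section{Preliminaries}

\subsection{Sobolev spaces and the rapid decay property}

Let $\Gamma,\Lambda$ be groups with finite symmetric generating sets $S,S'$. We identify group elements with the corresponding unitaries. For $f=\sum\widehat f(g)g$ put
\[
\norm f_{H^s}^2=\sum_g(1+|g|)^{2s}|\widehat f(g)|^2 .
\]
The \emph{degree} of $f\in\C\Gamma$ is the largest length in its support. Let $\OO(\Gamma)$ consist of those $f$ for which $\sum e^{2\delta|g|}|\widehat f(g)|^2<\infty$ for some $\delta>0$. We say that $\Gamma$ has \emph{rapid decay of order $\sigma$} if $\norm f\leq C\norm f_{H^\sigma}$ on $\C\Gamma$. Then $H^\sigma(\Gamma)\subseteq C^*_r\Gamma$. The infimum of such $\sigma$ is the degree of rapid decay $\mathrm{rd}(\Gamma)$.

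\subsection{Groups with expanding links}

The \emph{maximal correlation} of finitely valued random variables $a,b$ is the norm of $\phi(b)\mapsto\E(\phi(b)\,|\,a)$ on mean zero functions in $L^2$.

\begin{definition}\label{def-Z}
Let $A\geq1$. A finitely generated group $\Gamma$ has \emph{property $(Z_A)$} if there are an integer $n\geq2$ and random elements $a,b,c\in\Gamma$ with $abc=e$ such that
\begin{enumerate}
\item each value of $a$, $b$ or $c$ has probability at least $2^{-n}$;
\item any two of $a,b,c$ have maximal correlation at most $n^{-A}$;
\item the elements $a'a''^{-1}$, where $a',a''$ are values of $a$, generate a subgroup $\Gamma_0$ of finite index.
\end{enumerate}
\end{definition}

This property passes to quotients. For $A\geq2$, which we always assume, it implies property (T). Indeed, the weighted spectral criterion \cite[Section 5.5]{BHV08} applies to the stabilizer of a component of the weighted complex in Section \ref{sec-red}, and this stabilizer has finite index. Thus, if $\Gamma$ is icc, the conjugation action on $\ell^2\Gamma\ominus\C1$ of every finite index subgroup has a spectral gap.

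\subsection{Examples}\label{sec-ex}

\subsubsection{Random groups}
Fix $m\geq2$ and $\frac13<d<\frac12$. Let $\Gamma$ be the quotient of $\mathbb F_m$ by $\lfloor(2m-1)^{dl}\rfloor$ independent uniform cyclically reduced words of length $l$. With probability tending to $1$ as $l\to\infty$, the presentation is aspherical and $\Gamma$ is torsion-free and non-elementary hyperbolic \cite{Ol05}. Such a group is icc and has rapid decay of order $2$ \cite{Ha88,Ni17}.

For each fixed $A$, it also has $(Z_A)$ with probability tending to $1$. To see this, fix a letter $x$ and write $l=l_1+l_2+l_3$ with $|l_i-l/3|<1$. Let $W_i$ be the set of reduced words of length $l_i$ which end with $x$ and do not begin with $x^{-1}$. The number $R$ of relators in $W_1W_2W_3$ is of order $(2m-1)^{dl}$, and these relators are independent uniform samples from $W_1\times W_2\times W_3$. Let $(a,b,c)$ be one of them, chosen uniformly.

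The number $\eps=(l(2m-1)^{l/3}/R)^{1/2}$ is exponentially small in $l$. By Chernoff's inequality the laws of $a,b,c$ are uniform up to factors $1+O(\eps)$. By the matrix Bernstein inequality \cite[Theorem 1.6]{Tr12}, the matrix of the joint law of $(a,b)$, multiplied by $(|W_1||W_2|)^{1/2}$, is within $O(\eps)$ in norm of its rank one expectation. The same holds for the other pairs. So the maximal correlations are $O(\eps)$, and we can take $n=\lceil\log_2R\rceil=O(l)$.

It remains to check (3). Let $H\leq\mathbb F_m$ be generated by $W_1W_1^{-1}$. Two reduced words of the same length $1$ or $2$, not beginning with $x^{-1}$, have a common continuation into $W_1$. Hence they lie in the same coset of $H$. It follows that $Hxz$ does not depend on the letter $z$, so $H$ has index at most $2$.

\subsubsection{$\widetilde A_2$-groups}
These groups act simply transitively, by type-rotating automorphisms, on the vertices of a thick $\widetilde A_2$-building of order $q$ \cite{CMSZ93}. They are icc, since a non-trivial automorphism of the building has unbounded displacement. They have rapid decay of order $5$, because the Haagerup inequality of \cite{RRS98} bounds the constant for words of shape $(i,j)$ by $(1+i+j)^{7/2}$.

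Let $abc=e$ be a uniformly chosen relation of the triangle presentation. Each pair among $a,b,c$ is a uniform incident pair in a projective plane of order $q$, so its maximal correlation is $\sqrt q/(q+1)$. Each value has probability $(q^2+q+1)^{-1}$, and $\Gamma_0$ is the type-preserving subgroup of index $3$. Hence $(Z_A)$ holds for all $q\geq q_0(A)$.

\subsection{Stable isomorphisms and approximate intertwiners}\label{sec-setup}

From now on $\Gamma,\Lambda$ are icc and an isomorphism $L\Gamma\cong(L\Lambda)^t$ is given. We may then write $L\Gamma=1_\Gamma\M1_\Gamma$ and $L\Lambda=1_\Lambda\M1_\Lambda$ for two projections in a II$_1$ factor $\M$. We normalize its trace by $\tau(1_\Gamma)=1$. On matrices over $\M$, the norm $\norm\cdot_2$ comes from $\mathrm{Tr}\otimes\tau$, where $\mathrm{Tr}$ is \emph{not} normalized.

A \emph{column} is an element of $(1_\Lambda L^2(\M)1_\Gamma)^r$, where $r\geq t$. Matrices over $L\Lambda$ act on the left of columns, and $\Gamma$ acts on the right. A column $w$ is \emph{isometric} if $w^*w=1_\Gamma$. The maps $f\mapsto wfw^*$ with $w$ isometric are exactly the unitary conjugates of the given isomorphism.

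For a contraction $u$ between Hilbert spaces and unit vectors $\xi,\eta$, put
\[
D(u;\xi,\eta)=(2-2\,\mathrm{Re}\la u\xi,\eta\ra)^{1/2}.
\]
Then $D^2$ is affine in $u$, $D(1;\xi,\eta)=\norm{\xi-\eta}$, and $\norm{u\xi-\eta}\leq D(u;\xi,\eta)=D(u^*;\eta,\xi)$. We also put $u^\flat=\frac12(3u-uu^*u)$.

\begin{lemma}\label{lem-D}
\begin{enumerate}
\item $D(vu;\xi,\zeta)\leq D(u;\xi,\eta)+D(v;\eta,\zeta)$.
\item If $\norm u\leq2$, then $u^\flat$ is a contraction and
\[
D(u^\flat;\xi,\eta)\leq2\max\{\norm{u\xi-\eta},\norm{u^*\eta-\xi}\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use
$\la u\xi,v^*\zeta\ra=\la u\xi-\eta,v^*\zeta-\eta\ra+\la u\xi,\eta\ra+\la\eta,v^*\zeta\ra-1$.
For (2), note that $|3x-x^3|\leq2$ on $[0,2]$. With $\alpha=u\xi-\eta$ and $\beta=u^*\eta-\xi$, expansion gives
$D(u^\flat;\xi,\eta)^2=\norm\alpha^2+\norm\beta^2+\mathrm{Re}\la\alpha,u\beta\ra$.
\end{proof}

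A family $(u(g))_{g\in\Sigma}$ of square matrices is \emph{symmetric} if $u(g^{-1})=u(g)^*$. To \emph{symmetrize} a family is to replace $u(g)$ by $\frac12(u(g)+u(g^{-1})^*)$. For a family of contractions indexed by a finite set $\Sigma\subseteq\Gamma$ and a unit column $k$, put
\[
\err(u,k)=\max_{g\in\Sigma}D(u(g);k,kg).
\]

\subsection{The cost of a non-commutative polynomial}

For a finite set $S$ with an involution $g\mapsto g^{-1}$, let $\F_S$ be the $*$-algebra of polynomials \emph{without constant term} in free variables $Z_g=Z_{g^{-1}}^*$. A \emph{bimodule} is a Hilbert space with commuting left and right $*$-actions of $\F_S$ in which the variables act as contractions. A rectangular matrix $F$ over $\F_S$ has \emph{cost at most $L$} if
\begin{itemize}
\item its entries have degree at most $L$;
\item $\norm{F(u)}\leq1$ for every symmetric family of contractions $u$;
\item for each vector $\xi$ in a bimodule, the matrix $[F,\xi]=(F_{il}\xi-\xi F_{il})_{i,l}$ has Hilbert--Schmidt norm at most $L\max_g\norm{Z_g\xi-\xi Z_g}$.
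\end{itemize}
Every $F$ satisfying the second condition has finite cost. Taking $\xi=1$ in $L^2(M_r(\M))$, we get for symmetric families of contractions $u,u'$ in $M_r(\M)$
\begin{equation}\label{eq-lip}
\norm{F(u)-F(u')}_2\leq L\max_g\norm{u(g)-u'(g)}_2 .
\end{equation}

We use the following rules for upper bounds on costs.
\begin{itemize}
\item Adjoints preserve the cost, as one sees from the conjugate bimodule.
\item Costs add under products, since $[FG,\xi]=F[G,\xi]+[F,\xi]G$.
\item Costs multiply under substitution, as one sees from the bimodule of matrices and the vector $1\otimes\xi$.
\item Convex combinations do not increase the largest cost. Neither does the formation of an \emph{integral operator} $\big(\sqrt{\nu(i)\nu'(l)}\,F(i,l)\big)_{i,l}$, where $\nu,\nu'$ are probability measures on finite sets.
\item For $\frac12\leq c\leq1$, passing from $F$ to $(F/c)^\flat$ multiplies the cost by at most $15$.
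\end{itemize}

\section{Error reduction under the expansion of links}\label{sec-red}

Let $\Gamma$ have $(Z_A)$ and put $\lambda=n^{-A}$. In this section $\alpha\lesssim\beta$ means $\alpha\leq n^C\beta$ for an absolute constant $C$.

Let $V_0,V_1,V_2$ be three copies of $\Gamma$. On triples $(x,y,z)\in V_0\times V_1\times V_2$ consider the measure
\[
\mu(x,y,z)=\mathbb P(a=xy^{-1},\ b=yz^{-1},\ c=zx^{-1}).
\]
It is invariant under right translation and its one-point marginals are counting measures. Triples in its support are \emph{triangles}, and their sides are \emph{edges}. Conditional expectations refer to $\mu$.

The vector valued functions $\phi$ of a triangle that occur below have translation invariant norm. We write $\norm\phi$ for the root mean square norm when one vertex is fixed; it does not depend on which vertex this is. If $\phi$ depends only on $(y,z)$, then
\begin{equation}\label{eq-mix}
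\norm{\E(\phi\,|\,x,y)-\E(\phi\,|\,y)}\leq\lambda\norm\phi ,
\end{equation}
and the same holds after any permutation of $x,y,z$.

A \emph{section} over $V_i$ is a function $k(v)=k_iv$, where $k_i$ is a column. We identify it with $k_i$. A \emph{connection} assigns to each oriented edge a contraction $u(v,v')=u(v',v)^*$, which is a matrix over $L\Lambda$, invariantly under right translation. Its size depends only on the types of $v,v'$. Given a section $k$ of unit columns over all three $V_i$, the \emph{error} of $(u,k)$ is the root mean square of $D(u(v,v');k(v'),k(v))$, maximized over the three types of edges. A connection is \emph{flat} if $u(v,v')=w(v)w(v')^*$ for a section $w$ of isometric columns.

\begin{lemma}\label{lem-step}
Let $(u,k)$ have error at most $\eps\leq\sqrt\lambda/(8n)$. Then there are a pair $(u',k')$ with error $\lesssim\sqrt\lambda\,\eps$ and a contraction $J$ with $D(J;k_0,k_0')\lesssim\eps/\sqrt\lambda$. The matrices $u'$ and $J$ are polynomials in $u$ of cost $\lesssim1$, and the polynomials giving $u'$ take flat connections to flat connections.
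\end{lemma}

\begin{proof}
\emph{Step 1: transport in a link.} Fix $x\in V_0$. Choose $z_0$ according to $\mu(\cdot\,|\,x)$, and then successively $y_i$ according to $\mu(\cdot\,|\,x,z_{i-1})$ and $z_i$ according to $\mu(\cdot\,|\,x,y_i)$. This chain is stationary and reversible. The density $p_x$ of $(z_0,z_n)$ with respect to the product of its marginals satisfies $|p_x-1|\leq2^n\lambda^{2n}\leq\lambda$. Put
\[
B_x(z,z')=\E\big(u(z_0,y_1)u(y_1,z_1)\cdots u(y_n,z_n)\,\big|\,z_0=z,\ z_n=z'\big).
\]
Then $B_x(z,z')^*=B_x(z',z)$. Since $p_x\geq\frac12$, Lemma \ref{lem-D}(1) gives
\begin{equation}\label{eq-B}
\E\,D(B_x(z,z');k(z'),k(z))^2\leq8n^2\eps^2
\end{equation}
for $z,z'$ independent given $x$. Define $B_y(z,z')$ for $y\in V_1$ by exchanging $V_0$ and $V_1$.

\emph{Step 2: local and global averages.} For a section $\xi$ over $V_2$, let $[\xi]_x$ be its restriction to the neighbours of $x$, regarded as an element of $L^2(\mu(\cdot\,|\,x))$. Indexing these neighbours by the values of $c$, we see that $x\mapsto[\xi]_x$ is a section of longer columns, with the same norm as $\xi$. Define $[\xi]_y$ similarly. Put $\delta=\eps+\norm{\xi-k_2}$.

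Let $(X\xi)(y)=\E(u(y,z)\xi(z)\,|\,y)$ and $M_0=(X^*X)^n$. Let $M_1$ be the analogous operator obtained with $V_0$ in place of $V_1$. If $\mathbf B_x$ is the integral operator with kernel $B_x$, we claim that
\begin{equation}\label{eq-loc}
\norm{\mathbf B_x[\xi]_x-[M_0\xi]_x}\lesssim\lambda\delta,\qquad\norm{\mathbf B_y[\xi]_y-[M_1\xi]_y}\lesssim\lambda\delta .
\end{equation}
Applying (\ref{eq-mix}) to $u(y,z)\xi(z)-k(y)$ gives
\[
\norm{\E(u(y,z)\xi(z)\,|\,x,y)-(X\xi)(y)}\leq\lambda\delta,
\]
and there is a similar estimate for $X^*$. Each of the sections $\xi,X\xi,X^*X\xi,\dots,M_0\xi$ is within $2n\delta$ of $k$. Telescoping over the $2n$ steps of the chain, we get the first estimate in (\ref{eq-loc}) with the kernel $p_xB_x$ in place of $B_x$. As $p_x(z,\cdot)-1$ has mean zero, the two kernels give results that differ by
\[
\sum_{z'}\mu(z'\,|\,x)\,(p_x(z,z')-1)\,\big(B_x(z,z')\xi(z')-k(z)\big).
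\]
By (\ref{eq-B}) this has norm $\lesssim\lambda\delta$. The second estimate is symmetric.

\emph{Step 3: transport between links.} For an edge $(x,y)$, let $T(y,x)$ be the integral operator from $L^2(\mu(\cdot\,|\,x))$ to $L^2(\mu(\cdot\,|\,y))$ with kernel
\[
(z'',z')\longmapsto\E\big(B_y(z'',z)B_x(z,z')\,\big|\,x,y\big),
\]
where the average is over $z$. Up to errors $\lesssim\lambda\delta$, the following functions of $z''$ agree:
\begin{align*}
(T(y,x)[\xi]_x)(z'')&\approx\E\big(B_y(z'',z)(M_0\xi)(z)\,\big|\,x,y\big)\\
&\approx\E\big(B_y(z'',z)(M_0\xi)(z)\,\big|\,y\big)\approx(M_1M_0\xi)(z'').
\end{align*}
The first step is (\ref{eq-loc}) with Jensen's inequality, and the last is (\ref{eq-loc}) for $M_0\xi$. The middle step is (\ref{eq-mix}) for the function $\phi(y,z)=B_y(\cdot,z)(M_0\xi)(z)-[k_2]_y$, which has norm $\lesssim\delta$ by (\ref{eq-B}). The adjoint of $T(y,x)$ has the same form with $x$ and $y$ exchanged. So, with $M=M_1M_0$,
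\begin{equation}\label{eq-T}
\norm{T(y,x)[\xi]_x-[M\xi]_y}+\norm{T(y,x)^*[\xi]_y-[M^*\xi]_x}\lesssim\lambda(\eps+\norm{\xi-k_2}).
\end{equation}

\emph{Step 4: change of gauge.} We have $D(X;k_2,k_1)\leq\eps$, and likewise for $V_0$, so $D(M;k_2,k_2)\leq4n\eps$. Thus the self-adjoint contraction $Y(\xi,\xi')=(M^*\xi',M\xi)$ and the vector $\zeta=(k_2,k_2)$ satisfy $\la(1-Y)\zeta,\zeta\ra\leq16n^2\eps^2$. Put $(\xi,\xi')=1_{[1-\lambda,1]}(Y)\zeta$. By the spectral theorem,
\[
\norm{\xi-k_2},\ \norm{\xi'-k_2}\leq\frac{4n\eps}{\sqrt\lambda}\leq\frac12,\qquad\norm{M\xi-\xi'},\ \norm{M^*\xi'-\xi}\leq4n\sqrt\lambda\,\eps .
\]
In particular $\norm\xi$ and $\norm{\xi'}$ differ by at most $4n\sqrt\lambda\,\eps$. Define
\[
k'(x)=[\xi]_x/\norm\xi,\qquad k'(y)=[\xi']_y/\norm{\xi'},\qquad u'(y,x)=T(y,x)^\flat .
\]
By (\ref{eq-T}) and Lemma \ref{lem-D}(2), the error on the edges between $V_0$ and $V_1$ is $\lesssim\sqrt\lambda\,\eps$. At $x=e$, the block column $J=(\sqrt{\mu(z|x)}\,u(z,x))_z$ satisfies $D(J;k_0,[k_2]_x)\leq\eps$. Hence $D(J;k_0,k'_0)\lesssim\eps/\sqrt\lambda$.

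\emph{Step 5: the remaining edges.} The link of $z\in V_2$ consists of edges between $V_0$ and $V_1$. So Step 1, applied to $u'$, gives contractions $B'_z(x,x')$. For a value $c_0$ of $c$ put
\[
k'(z)=k'_0c_0^{-1}z,\quad u'(x,z)=B'_z(x,c_0^{-1}z),\quad u'(y,z)=\E(u'(y,x)u'(x,z)\,|\,y,z).
\]
By (\ref{eq-B}) for $B'_z$, we can choose $c_0$ so that the error on the edges $(x,z)$ is $\lesssim\sqrt\lambda\,\eps$. Lemma \ref{lem-D}(1) gives the same bound on the edges $(y,z)$.

The cost of the construction is $O(n^2)$. If $u$ is flat with section $w$, then $B_x(z,z')=w(z)w(z')^*$ and $T(y,x)=[w]_y[w]_x^*=T(y,x)^\flat$. So $u'$ is flat for every choice of $c_0$.
\end{proof}

\begin{theorem}\label{thm-red}
For every $N\geq1$ there is $A$ with the following property. Let $\Gamma$ have $(Z_A)$ and let $\Sigma\subseteq\Gamma_0$ be finite and symmetric. There is a constant $K$ such that, whenever $L\geq K$ and $(u(g))_{g\in S}$ is a symmetric family of contractions with $\err(u,k)\leq\eps\leq1/K$, we can find a symmetric family $(F(h))_{h\in\Sigma}$ and a matrix $J$ over $\F_S$, of cost at most $L$, and a unit column $\widehat k$, with
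\[
\err(F(u),\widehat k)\leq L^{-N}\eps,\qquad D(J(u);k,\widehat k)\leq K\eps .
\]
Moreover, for every isometric column $w$ and every $h\in\Sigma$,
\begin{equation}\label{eq-HS}
\norm{F(h)(u)}_2\leq1+L\max_{g\in S}\norm{u(g)-wgw^*}_2 .
\end{equation}
\end{theorem}

\begin{proof}
Write each value of $a,b,c$ as a non-empty word in $S$. The corresponding words in $u$ form a connection, whose error for $k_0=k_1=k_2=k$ is $O(\eps)$. Let $C\geq1$ be the absolute exponent in Lemma \ref{lem-step} and take $A=2C(N+2)$. After $i$ applications of the lemma, the cost is $O(n^{Ci})$ and the error is $O(n^{-C(N+1)i}\eps)$.

Let $\widehat k$ be the value of the last section at $e\in V_0$, and let $J$ be the product of the $i$ connecting contractions. The bounds for $J$ follow by summing geometric series. Each $h\in\Sigma$, regarded as a vertex of $V_0$, is joined to $e$ by a fixed non-empty path of edges. Let $F(h)$ be the product of the last connection along this path, and symmetrize. This changes the cost and the error by bounded factors. The largest $i$ for which our cost bound is at most $L$ gives an error $O(L^{-N-1}\eps)$, which suffices for large $L$.

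The family $(wgw^*)_g$ gives a flat connection. So $F(h)$ takes this family to $\widehat wh\widehat w^*$ for an isometric column $\widehat w$, and (\ref{eq-HS}) follows from (\ref{eq-lip}).
\end{proof}

\section{Sobolev regularity of stable isomorphisms}\label{sec-reg}

Theorem \ref{thm-red} controls the matrices $F(h)(u)$ accurately on the range of $\widehat k$ only. In this section we first keep the trace of the remaining part small, and then remove that part by using the same construction for $\Lambda$. Rapid decay is not needed here.

\subsection{Almost invariant columns}

\begin{lemma}\label{lem-gap}
Let $\Gamma$ have property (T), and let $\Sigma$ be a finite symmetric set generating a subgroup of finite index. There are $C$ and $\gamma\in(0,\frac12)$, depending only on $\Gamma$ and $\Sigma$, such that the following hold for each symmetric family of contractions $(u(g))_{g\in\Sigma}$.
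\begin{enumerate}
\item Every unit column $\xi$ is within $C\err(u,\xi)$ of an isometric column.
\item Suppose that $\norm{u(g)}_2\leq\frac43$ for all $g$, and put
\[
X\xi=\frac\xi2+\frac1{2|\Sigma|}\sum_{g\in\Sigma}u(g)\xi g^{-1}.
\]
If $k$ is a unit column with $\norm{Xk-\alpha k}_2\leq\eps$ and $1-\frac\gamma2\leq\alpha\leq1$, then for all $\xi$ and $m\geq1$
\[
\norm{X^m\xi-\alpha^m\la\xi,k\ra k}_2\leq(1-\gamma)^m\operatorname{dist}(\xi,\C k)+Cm\eps\norm\xi_2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use the Araki--Yamagami inequality $\norm{\,|\xi|-|\eta|\,}_2\leq\sqrt2\norm{\xi-\eta}_2$. It follows by applying $\tau(ff')\leq\tau(|f||f'|)$ to self-adjoint off-diagonal matrices. Let $V$ be the isometry with blocks $u(g)$ and $(1-u(g)^*u(g))^{1/2}$. Then $|V\xi|=|\xi|$, and the distance from $V\xi$ to $(\xi g,0)$ is $D(u(g);\xi,\xi g)$. Hence $\norm{\,|\xi|-g^{-1}|\xi|g}_2\leq\sqrt2\err(u,\xi)$. The spectral gap gives
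\begin{equation}\label{eq-mod}
\norm{\,|\xi|-1_\Gamma}_2\leq C\err(u,\xi).
\end{equation}
Since $\M$ is a finite factor and $r\geq t$, the polar part of $\xi$ extends to an isometric column. This column has the required property.

(2) We have $0\leq X\leq1$. We show that $E=1_{(1-\gamma,1]}(X)$ has rank at most one if $\gamma$ is small. A unit vector $\xi$ in its range has $\err(u,\xi)=O(\sqrt\gamma)$, so $\norm{\xi^*\xi-1_\Gamma}_1=O(\sqrt\gamma)$ by (\ref{eq-mod}). Suppose that the range contains two orthonormal vectors, and let $\Xi$ be the matrix with these two columns. By polarization, $\norm{\Xi^*\Xi-1}_1=O(\sqrt\gamma)$. So $\Xi$ is within $O(\gamma^{1/4})$ of its polar part $W$, and
\[
\norm{u(g)}_2\geq\norm{u(g)W}_2\geq\sqrt2-O(\gamma^{1/4})>\tfrac43,
\]
a contradiction.

Now $\norm{(1-E)k}_2\leq2\eps/\gamma$. As $E$ has rank at most one, it follows that $\norm{E\zeta}_2\leq(2\eps/\gamma)\norm\zeta_2$ for $\zeta\perp k$. Thus $\norm{X^m\zeta}_2\leq((1-\gamma)^m+2\eps/\gamma)\norm\zeta_2$. Finally, $\norm{X^mk-\alpha^mk}_2\leq m\eps$.
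\end{proof}

\subsection{Fast polynomial approximation}

A matrix over $\F_{S'}$ written without an argument is evaluated at the generators of $\Lambda$.

\begin{proposition}\label{prop-seq}
For every $N\geq1$ there is $A$ such that the following holds if $\Gamma$ has $(Z_A)$. For all sufficiently large $L$ and all $\delta>0$, there are isometric columns $k_j$, numbers $c_j\in[1-\delta,1]$, symmetric families $Q_j,u_j$ indexed by $S$, and matrices $J_j$ $(j\geq0)$. The $Q_j(g),u_j(g),J_j$ are matrices over $\F_{S'}$ of cost $O(L^j)$, and
\begin{enumerate}
\item $\norm{Q_j(g)k_j-c_jk_jg}_2$, $\norm{u_j(g)k_j-k_jg}_2$ and $\|J_j^*k_{j+1}-k_j\|_2$ are at most $\delta L^{-Nj}$;
\item $\|u_j(g)-k_jgk_j^*\|_2\leq\delta$;
\item $\norm{Q_0(g)}_2\leq1$, and for each symmetric family $v$ of contractive matrices over $\M$, indexed by $S'$, the sequence $\max_g\norm{Q_j(g)(v)}_2$ is non-increasing.
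\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Sigma_1$ be a finite symmetric generating set of a subgroup of $\Gamma_0$ which is normal and of finite index in $\Gamma$. Let $\Sigma$ be the union of $\Sigma_1$ and the sets $g^{-1}\Sigma_1g$, $g\in S$. Choose $\gamma$ which works in Lemma \ref{lem-gap} for each of these sets. We use Theorem \ref{thm-red} with exponent $2N+1$ and cost $\sqrt L$. Put $\eps_j=\eps_0L^{-Nj}$, where $\eps_0$ is sufficiently small in terms of $L$ and $\delta$. The constants $C$ below do not depend on $L$, $j$ or $\eps_0$.

Choose any isometric $k_0$ and put $c_0=1$. The universal $C^*$-algebra of a symmetric family of contractions indexed by $S'$ maps onto $C_r^*\Lambda$. By Kaplansky's density theorem, followed by rescaling and symmetrization, there is a family $Q_0$ of finite cost with $\norm{Q_0(g)}_2\leq1$ and $\norm{Q_0(g)-k_0gk_0^*}_2\leq\eps_0$.

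Suppose that $\norm{Q_j(g)}_2\leq1$, that $\norm{Q_j(g)k_j-c_jk_jg}_2\leq\eps_j$, and that $|c_{i+1}-c_i|\leq C\eps_i$ for $i<j$. Then
\[
\|Q_j(g)-k_jgk_j^*\|_2^2\leq2(1-c_j+\eps_j)\leq C\eps_0 .
\]
Put $u_j(g)=(Q_j(g)/c_j)^\flat$. It is within $C\sqrt{\eps_0}$ of $k_jgk_j^*$, and $\err(u_j,k_j)\leq4\eps_j$ by Lemma \ref{lem-D}(2). Theorem \ref{thm-red} and Lemma \ref{lem-gap}(1) give $\widehat u=F(u_j)$, $J_j=J(u_j)$ and an isometric column $k=k_{j+1}$ with
\[
\err(\widehat u,k)\leq\eps':=CL^{-N-\frac12}\eps_j,\qquad D(J_j;k_j,k)\leq C\eps_j,\qquad\norm{\widehat u(h)}_2\leq\tfrac43 .
\]

Put $R(g)=J_jQ_j(g)J_j^*$ and $c(g)=\la R(g)k,kg\ra$. Both $R(g)kg^{-1}$ and $R(g)^*kg$ are within $C\eps_j$ of $c_jk$. In particular $|c(g)-c_j|\leq C\eps_j$. Consider the averaging map
\[
\Phi_g(R)=\frac R2+\frac1{2|\Sigma_1|}\sum_{h\in\Sigma_1}\widehat u(h)\,R\,\widehat u(g^{-1}hg)^* .
\]
Let $X$ and $X_g$ be the operators of Lemma \ref{lem-gap} for the restrictions of $\widehat u$ to $\Sigma_1$ and $g^{-1}\Sigma_1g$. For every contraction $R$,
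\[
\norm{\Phi_g(R)kg^{-1}-X(Rkg^{-1})}_2\leq\eps',\qquad\norm{\Phi_g(R)^*kg-X_g(R^*kg)}_2\leq\eps' .
\]
Take $m=\lceil\gamma^{-1}(N+1)\log L\rceil$ and $R'(g)=\Phi_g^m(R(g))$. Lemma \ref{lem-gap}(2) with $\alpha=1$ gives
\[
\norm{R'(g)k-c(g)kg}_2+\|R'(g)^*k-\overline{c(g)}kg^{-1}\|_2\leq Cm\eps' .
\]
Let $c_{j+1}=\min_g|c(g)|$, and let $Q_{j+1}$ be the symmetrization of $c_{j+1}c(g)^{-1}R'(g)$. For large $L$ we have $Cm\eps'\leq\eps_{j+1}$, and the cost has grown by a factor of at most $Cm\sqrt L\leq L$.

Each $Q_{j+1}(g)$ is a convex combination of products $GQ_j(g')G'$, where $g'\in S$ and $G,G'$ are contractive under every substitution of contractions. This gives (3) and completes the induction. Assertions (1) and (2) hold because $\eps_0$ is small.
\end{proof}

\subsection{Composing the two directions}

\begin{theorem}\label{thm-reg}
For every $s\geq0$ there is $A$ such that the following holds if $\Gamma$ and $\Lambda$ have $(Z_A)$. There are $x\in1_\Lambda\M1_\Gamma$ and a non-zero $b\in L\Gamma\cap H^s(\Gamma)$ with
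\[
x^*x\geq bb^*\qquad\text{and}\qquad xgx^*\in H^s(\Lambda)\quad\text{for all }g\in\Gamma .
\]
\end{theorem}

\begin{proof}
Take $N>6s+4$, and take $L\geq2$ large enough for both groups. Let $\gamma,\gamma'$ be the constants of Lemma \ref{lem-gap} for $(\Gamma,S)$ and $(\Lambda,S')$. Consider any sequence given by Proposition \ref{prop-seq} with $\delta\leq\gamma/2$. Put $G_j=J_0^*\cdots J_{j-1}^*$, which has cost $O(L^j)$. The contractions $G_jk_j$ converge in $L^2$, at the rate $O(L^{-Nj})$, to a contraction $\kappa$. Since $\norm{\kappa-k_0}_2\leq2\delta$, we have $\kappa\neq0$.

Now apply the proposition with $\Gamma$ and $\Lambda$ exchanged, with a parameter $\delta'\leq\gamma'/2$ that is small in terms of the first sequence. This changes the normalization of $\tau$ only by a constant. We obtain $k_j'$, $G_j'$, $\kappa'$, and families $v_j$ of matrices over $\C\Gamma$ in place of the $u_j$. Put
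\[
y_j=(1\otimes k_j')k_j,\qquad y=(1\otimes\kappa')\kappa=(\kappa'_i\kappa_l)_{i,l}.
\]
These are columns over $L\Gamma$, and $y_j$ is isometric. For small $\delta'$, the column $y$ is close to $(1\otimes k'_0)\kappa$, so $y\neq0$. The definition of cost, applied to the vector $k'_j$, shows that every $F$ over $\F_{S'}$ of cost $O(L^j)$ satisfies
\begin{equation}\label{eq-sub}
\norm{F(v_j)y_j-(1\otimes k'_j)Fk_j}_2=O(L^{(1-N)j}).
\end{equation}

We first approximate $y_j$ by polynomials in $\Gamma$. The contractions $U_j(g)=Q_j(g)(v_j)$ have degree $O(L^{2j})$. The value of $Q_0(g)$ at the family $(k_j'hk_j'^*)_{h\in S'}$ is $(1\otimes k_j')Q_0(g)(1\otimes k'_j)^*$. So Proposition \ref{prop-seq}(2), (3) and (\ref{eq-lip}) give, uniformly in $j$,
\[
\max_g\norm{U_j(g)}_2\leq\max_g\norm{Q_0(g)(v_j)}_2\leq1+O(\delta')\leq\tfrac43 .
\]
Let $X_j$ be the operator of Lemma \ref{lem-gap} for $U_j$, acting on columns over $L^2(L\Gamma)$. By (\ref{eq-sub}),
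\[
\norm{X_jy_j-\alpha_jy_j}_2=O(L^{(1-N)j}),\qquad\alpha_j=\tfrac12(1+c_j)\geq1-\tfrac\gamma4\geq(1-\gamma)^{1/4}.
\]
Also by (\ref{eq-sub}), the contractions $W_j=(1\otimes G'_j)G_j(v_j)$, which have degree $O(L^{2j})$, satisfy $\norm{W_jy_j-y}_2=O(L^{(1-N)j})$.

Fix a column $z$ over $\C\Gamma$ with $\la z,y\ra=1$. Then $\beta_j=\la W_j^*z,y_j\ra\to1$. For large $j$, let $m=O(j)$ be the least integer with $(1-\gamma)^m\leq L^{-Nj}$, and put
\[
\widetilde y_j=\beta_j^{-1}\alpha_j^{-m}X_j^m(W_j^*z).
\]
This column has degree $O(L^{3j})$. The map $X_j$ is contractive for the operator norm, so $\norm{\widetilde y_j}=O(L^{Nj/4})$. By Lemma \ref{lem-gap}(2), $\norm{\widetilde y_j-y_j}_2=O(L^{(2-3N/4)j})$.

Let $F$ be a fixed square matrix over $\F_{S'}$ of finite cost and of the size of $\kappa$. By (\ref{eq-sub}), $y_j^*(G_j^*FG_j)(v_j)y_j$ is within $O(L^{(1-N)j})$ of $\kappa^*F\kappa$. Therefore the polynomials
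\[
W_j\widetilde y_j\qquad\text{and}\qquad\widetilde y_j^{\,*}\,(G_j^*FG_j)(v_j)\,\widetilde y_j,
\]
which have degree $O(L^{3j})$, approximate $y$ and $\kappa^*F\kappa$ within $O(L^{(2-N/2)j})$ in $L^2$. Since $3s+2<N/2$, their telescoping series converge in $H^s$. Hence
\begin{equation}\label{eq-half}
\kappa'_i\kappa_l\in H^s(\Gamma),\qquad\kappa_l^*h\kappa_l\in H^s(\Gamma)\quad(h\in\Lambda).
\end{equation}

The second assertion of (\ref{eq-half}) involves only the first sequence, which was arbitrary subject to $\delta\leq\gamma/2$. As $\delta'\leq\gamma'/2$, it also holds for the second sequence with the groups exchanged. That is, $\kappa_i'^*g\kappa_i'\in H^s(\Lambda)$ for all $g\in\Gamma$. Choose $i,l$ with $b=\kappa'_i\kappa_l\neq0$ and put $x=\kappa_i'^*$.
\end{proof}

\section{Exponential decay under the rapid decay property}\label{sec-exp}

Throughout this section both groups have rapid decay of order $\sigma$, and both have $(Z_A)$ with $A$ given by Theorem \ref{thm-reg} for $s=3\sigma$.

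\subsection{Weighted estimates}

For $s\geq\sigma$, $0<\eps\leq1$, $\delta\geq0$ and $1\leq n\leq\infty$, consider the weight
\[
\omega(g)=(1+\eps|g|)^se^{\delta\min(|g|,n)}
\]
on $\Lambda$. We regard it as a Fourier multiplier and put $\norm f_\omega=\norm{\omega f}_2$. Let $L_f$ and $R_f$ be left and right multiplication on $L^2$. For matrices of a fixed size we have
\begin{gather}
\norm{ff'}_\omega\leq C_\eps\norm f_\omega\norm{f'}_\omega,\label{eq-alg}\\
\norm{\omega L_f\omega^{-1}-L_f}+\norm{\omega R_f\omega^{-1}-R_f}\leq C\norm{(\omega-1)f}_{H^\sigma},\label{eq-conj}
\end{gather}
with constants independent of $\delta$ and $n$. Both estimates follow by applying rapid decay to the absolute values of the Fourier coefficients. For the first one, use $(1+\eps|gh|)^s\leq2^s((1+\eps|g|)^s+(1+\eps|h|)^s)$. For the second, use $|\omega(gh)/\omega(h)-1|\leq\omega(g)-1$ and its analogue for $hg$.

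In particular $\OO(\Lambda)$ is a $*$-algebra, and multiplication by its elements is bounded on every $H^s$, $s\geq0$. We record three more consequences.
\begin{enumerate}
\item[(a)] If $f\in M_r(H^{3\sigma})$ is invertible in $M_r(L\Lambda)$, then $f^{-1}\in M_r(H^{2\sigma})$. Indeed, for $s=2\sigma$ and $\delta=0$, the right side of (\ref{eq-conj}) tends to $0$ with $\eps$. Hence holomorphic functional calculus takes $M_r(H^{3\sigma})$ into $M_r(H^{2\sigma})$.
\item[(b)] If $f_m\to f$ geometrically fast in $L^2$, and $\|e^{\delta|\cdot|}f_m\|_2$ grows at most geometrically for some $\delta>0$, then $f\in\OO$. This is H\"older's inequality applied to $f_{m+1}-f_m$.
\item[(c)] If $f\in M_r(\OO)$ is self-adjoint and $\phi$ is holomorphic near its spectrum, then $\phi(f)\in M_r(\OO)$. This follows from (b), because by the Bernstein--Walsh theorem $\phi$ is approximated geometrically fast, on a finite union of intervals containing the spectrum, by polynomials of degree $m$.
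\end{enumerate}

\subsection{From polynomial to exponential decay}

\begin{lemma}\label{lem-iso}
The algebra $C^*_r\Gamma$ is simple. There is an isometric column $w$ such that $P=ww^*\in M_r(\OO(\Lambda))$ and $wgw^*\in M_r(H^{2\sigma}(\Lambda))$ for all $g\in\Gamma$.
\end{lemma}

\begin{proof}
We combine the spectral gap with rapid decay, as in \cite{VV07}. Put $\Phi(f)=\frac12f+\frac1{2|S|}\sum_{g\in S}gfg^{-1}$. For $f\in\C\Gamma$, the element $\Phi^m(f)-\tau(f)$ has degree $O(m)$ and tends to $0$ geometrically in $L^2$. So it tends to $0$ in norm. By density the same holds for all $f\in C^*_r\Gamma$, which proves simplicity.

Let $x,b$ be as in Theorem \ref{thm-reg}. Then $b\in C^*_r\Gamma$, so $\Phi^m(bb^*)$ is invertible for large $m$. Thus, for some finite $E\subseteq\Gamma$, the column $\xi=(xg)_{g\in E}$ is bounded below. Also $\xi g\xi^*\in M_r(H^{3\sigma}(\Lambda))$ for all $g$. The range projection of $\xi$ therefore lies in $M_r(C^*_r\Lambda)$. By (c), it is at distance less than $1$ from a projection $P\in M_r(\OO(\Lambda))$. By (a), we may take $w=(P\xi\xi^*P+1-P)^{-1/2}P\xi$.
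\end{proof}

\begin{theorem}\label{thm-exp}
There is an isometric column $w$ with $wgw^*\in M_r(\OO(\Lambda))$ for all $g\in\Gamma$.
\end{theorem}

\begin{proof}
Let $w,P$ be as in Lemma \ref{lem-iso} and put $\rho_g=wgw^*$. We shall choose $u_g\in PM_r(\OO(\Lambda))P$ close to $\rho_g$ in $H^{2\sigma}$, for $g\in S$. All weights in this proof have $s=\sigma$.

\emph{Step 1: a gauge condition.} Put $Y_u\xi=|S|^{-1}\sum_gu_g\xi\rho_g^*$. On $L^2(M_r(L\Lambda))$, the number $1$ is a simple isolated eigenvalue of the self-adjoint operator $Y_\rho$, with eigenvector $P$. By (\ref{eq-conj}) with $\delta=0$ and $\eps$ small, it is also an algebraically simple isolated eigenvalue on $M_r(H^\sigma)$. So $Y_uz=\alpha z$, where $\alpha\to1$ and $z\to P$ in $H^\sigma$ as $u\to\rho$. Then $z=PzP$, and $z$ is invertible in $PM_r(H^\sigma)P$. The representation $\rho'=z\rho z^{-1}$ satisfies $|S|^{-1}\sum_gu_g\rho'_{g^{-1}}=\alpha P$, and $\rho'_g\to\rho_g$ in $H^\sigma$.

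\emph{Step 2: an elliptic system.} Fix an integer $l_0$. For $f=(f_g)_{g\in S}$, let $G_u(f)$ be the tuple consisting of
\[
f_g-Pf_gP,\qquad f_{g_1}\cdots f_{g_l}-P,\qquad\frac1{|S|}\sum_gu_gf_{g^{-1}}-\alpha P,
\]
where $g\in S$ and $g_1\cdots g_l=e$ runs over the relations of length $1\leq l\leq l_0$. Then $G_u(\rho')=0$. Let $T_u$ be the differential of $G_u$ at $f=u$.

For large $l_0$, there is $c>0$ with $\norm{T_\rho f}_2\geq2c\norm f_2$. By the first component of $G$, it is enough to check this when $f_g=Pf_gP$. Write $f_g=\beta_g\rho_g$. The second component of $T_\rho f$ consists of the cocycle relations for $\beta$ and $\mathrm{Ad}\,\rho$, and the third is $|S|^{-1}\sum\mathrm{Ad}\,\rho_g(\beta_{g^{-1}})$. If the bound failed for all $l_0$, an ultraproduct would give a non-zero cocycle $\beta$ for a unitary representation of $\Gamma$ with $\sum_g\beta_g=0$. By property (T), $\beta_g=g\zeta-\zeta$ for some $\zeta$ \cite[Theorem 2.12.4]{BHV08}. Then $\sum\norm{\beta_g}^2=-2\,\mathrm{Re}\sum\la\beta_g,\zeta\ra=0$, a contradiction.

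\emph{Step 3: the weighted estimate.} The operator $T_u$ is a fixed polynomial in the left and right multiplications by $u_g$ and $P$. Choose first $\eps$ small, then $u$ close to $\rho$, and then $\delta_0>0$ small in terms of $u$. By (\ref{eq-conj}) we have $\norm{\omega T_u\omega^{-1}-T_\rho}\leq c$ for all $\delta\leq\delta_0$ and all $n$. We can also arrange that $\norm u_\omega\leq\norm\rho_{H^\sigma}+1$.

Let $n<\infty$ and $f=\rho'-u$, so that $\norm f_\omega<\infty$. Expanding $G_u(u+f)=0$ and using (\ref{eq-alg}), we get
\begin{equation}\label{eq-quad}
c\norm f_\omega\leq\norm{G_u(u)}_\omega+C\norm f_\omega^2\qquad\text{whenever }\norm f_\omega\leq1,
\end{equation}
where $C$ is independent of $u,\delta,n$. Put $\eta=\min(1,c/2C)$. As $u\to\rho$, both $f$ and $G_u(u)$ tend to $0$ in $H^\sigma$. Moreover the entries of $G_u(u)$ belong to $\OO(\Lambda)$. So our choices can be made in such a way that $\norm f_\omega<\eta$ for $\delta=0$, and $\norm{G_u(u)}_\omega<c\eta/2$ for all $\delta\leq\delta_0$ and all $n$.

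Then (\ref{eq-quad}) excludes $\norm f_\omega=\eta$. For fixed $n$ this norm is continuous in $\delta$, so $\norm f_\omega<\eta$ at $\delta=\delta_0$. Letting $n\to\infty$ gives $\rho'_g\in M_r(\OO(\Lambda))$.

\emph{Step 4: unitarization.} Put $\Psi(\xi)=\frac12\xi+\frac1{2|S|}\sum_g\rho'_g\xi\rho_g'^*$. By the spectral gap of $\mathrm{Ad}\,\rho$, the sequence $\Psi^m(P)$ converges geometrically in $L^2$ to a positive multiple of $zz^*$. By (b) and (c), the elements $(zz^*)^{\pm1/2}$, computed in the corner, belong to $M_r(\OO(\Lambda))$. The isometric column $(zz^*)^{-1/2}zw$ therefore has the required property.
\end{proof}

\section{Invariance of Sobolev embedding properties, $C^*$-algebras and $\ell^2$-Betti numbers}

We can now prove the main result.

\begin{theorem}\label{thm-main}
For every $\sigma>0$ there is $A=A(\sigma)$ with the following property. Let $\Gamma,\Lambda$ be icc groups with property $(Z_A)$ and rapid decay of order $\sigma$. Then every isomorphism $L\Gamma\cong(L\Lambda)^t$ is unitarily conjugate, in a matrix algebra over $L\Lambda$, to an isomorphism $\theta:L\Gamma\to PM_r(L\Lambda)P$ which satisfies (\ref{eq-main}), with $P\in M_r(\OO(\Lambda))$ and $\theta(\OO(\Gamma))=PM_r(\OO(\Lambda))P$.
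\end{theorem}

\begin{proof}
Put $\theta(f)=wfw^*$ with $w$ from Theorem \ref{thm-exp}. By (\ref{eq-alg}), there are $\delta>0$ and $C$ such that $\|e^{\delta|\cdot|}\theta(f)\|_2\leq C^{m+1}\norm f_2$ whenever $f$ has degree at most $m$. Let $p_{>m}$ be the projection onto lengths greater than $m$. Since $\theta$ is isometric on $L^2$, there is an integer $B$ with
\[
\norm{p_{>Bm}\theta(f)}_2\leq\norm{p_{>m}f}_2+Ce^{-m}\norm f_2\qquad(f\in L^2,\ m\geq0).
\]
For $s>0$ we have $\norm f_{H^s}^2\approx\norm f_2^2+\sum_m(1+m)^{2s-1}\norm{p_{>m}f}_2^2$. Hence $\theta$ is bounded on every $H^s$, and it maps $\OO(\Gamma)$ into $M_r(\OO(\Lambda))$. By norm continuity it maps $C^*_r\Gamma$ into $M_r(C^*_r\Lambda)$.

Exchanging the groups gives $\theta'(f)=w'fw'^*$ with the corresponding properties. The isometric column $y=(1\otimes w')w$ over $L\Gamma$ satisfies $ygy^*=\theta'(\theta(g))$, where $\theta'$ acts entrywise. So $ygy^*$ has entries in $\OO(\Gamma)$. Put $X\xi=\frac12\xi+\frac1{2|S|}\sum_gygy^*\xi g^{-1}$, and choose a column $z$ over $\C\Gamma$ with $\la z,y\ra=1$. By the spectral gap, $X^mz\to y$ geometrically in $L^2$. By (b), $y$ has entries in $\OO(\Gamma)$. The formula
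\[
\theta^{-1}(f)=w^*fw=y^*\theta'(f)y
\]
now shows that $\theta^{-1}$ also preserves $\OO$, $C^*_r$ and every $H^s$.
\end{proof}

In the next two corollaries, $\Gamma$ and $\Lambda$ are as in Theorem \ref{thm-main} and $L\Gamma\cong(L\Lambda)^t$.

\begin{corollary}\label{cor-sob}
\begin{enumerate}
\item For every $d\geq0$ and $1<p<2$, the inequality (\ref{eq-sob}) holds for $\Gamma$ if and only if it holds for $\Lambda$. Moreover $\mathrm{rd}(\Gamma)=\mathrm{rd}(\Lambda)$.
\item $C^*_r\Gamma\otimes\mathcal K\cong C^*_r\Lambda\otimes\mathcal K$.
\end{enumerate}
\end{corollary}

\begin{proof}
By duality, (\ref{eq-sob}) says that $H^{d(\frac1p-\frac12)}\subseteq L^{p'}$. Rapid decay of order $s$ says that $H^s\subseteq L^\infty$. The maps $\theta$ and $\theta'$ are bounded on Sobolev spaces and preserve all $L^p$-norms up to constants, which gives (1). Since $C^*_r\Lambda$ is simple, $P$ is a full projection. So (2) follows from Brown's stable isomorphism theorem \cite{Br77}.
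\end{proof}

\begin{corollary}\label{cor-K}
Suppose in addition that both groups are torsion-free and satisfy the Baum--Connes conjecture. Then $t=1$ and $K_*(B\Gamma)\cong K_*(B\Lambda)$. If both have finite classifying spaces, then $\chi(\Gamma)=\chi(\Lambda)$. If these spaces are two-dimensional, then for all $i$
\[
H_i(\Gamma;\Z)\cong H_i(\Lambda;\Z)\qquad\text{and}\qquad\beta_i^{(2)}(\Gamma)=\beta^{(2)}_i(\Lambda).
\]
\end{corollary}

\begin{proof}
The assembly map identifies $K_*(B\Gamma)$ with $K_*(C^*_r\Gamma)$, and by Atiyah's $L^2$-index theorem the trace is integral on its image. The same holds for $\Lambda$. So Corollary \ref{cor-sob}(2) gives the isomorphism in $K$-homology. The traces $t$ and $1/t$ of $\theta(1)$ and $\theta'(1)$, taken with the canonical normalizations, are integers, so $t=1$. The Euler characteristic is $\operatorname{rank}K_0-\operatorname{rank}K_1$.

For a connected two-dimensional complex, $K_0=\Z\oplus H_2$ and $K_1=H_1$. Finally, infinite Kazhdan groups have $\beta^{(2)}_0=\beta^{(2)}_1=0$, so in dimension two $\beta_2^{(2)}=\chi$.
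\end{proof}

Hyperbolic groups and $\widetilde A_2$-groups satisfy the Baum--Connes conjecture \cite{La02,MY02}. With $A=A(5)$, Corollary \ref{cor-K} therefore applies to any two torsion-free groups with $(Z_A)$ from Subsection \ref{sec-ex}.

\begin{example}\label{ex-final}
\begin{enumerate}
\item Fix $m,m'\geq2$ and $d,d'\in(\frac13,\frac12)$. Let $\Gamma$ and $\Lambda$ be random groups with these parameters, relator lengths $l,l'$, and $R,R'$ relators. With probability tending to $1$ as $l,l'\to\infty$, the factors $L\Gamma$ and $L\Lambda$ are not stably isomorphic unless
\[
R-m=R'-m'.
\]
In particular, for a given number of generators and a given large length, different densities give non-isomorphic factors.
\item A torsion-free $\widetilde A_2$-group of order $q$ acts freely on its building. The quotient has one vertex, $q^2+q+1$ edges and $\frac13(q+1)(q^2+q+1)$ triangles, so $\chi=\frac13(q-1)^2(q+1)$. Hence there is $q_0$ such that torsion-free $\widetilde A_2$-groups of distinct orders $q,q'\geq q_0$ never have stably isomorphic von Neumann algebras. This includes those which are lattices in $PGL_3(\mathbb F_q(\!(X)\!))$.
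\end{enumerate}
\end{example}

\end{document}
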